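\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\De}{\Delta}
\newcommand{\ga}{\gamma}
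\newcommand{\de}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\ot}{\otimes}
\newcommand{\ov}{\overline}
\newcommand{\sub}{\subset}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\OSp}{\operatorname{OSp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{section}

\title[Descent of the chiral superstring measure]{Descent of the chiral superstring measure to the moduli space of spin curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the chiral superstring measure of genus $g$ is represented, up to total derivatives, by a holomorphic form on the moduli space of even spin curves
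with values in Heisenberg coinvariants if and only if $g\le 3$.
\end{abstract}

\maketitle

\section{Introduction}

The integrand of the bosonic string is built from a holomorphic form on the moduli space of curves, the Mumford form (see \cite{BK}).
The purpose of this paper is to decide whether the superstring has a similar form on the moduli space $S_g$ of even spin curves.
The chiral superstring integrand at fixed loop momenta lives on the moduli space $\cS_g$ of supercurves (see \cite{VV}, \cite{DP-split}).
Integrating out the odd moduli in a chart, one gets a top form on an open subset of $S_g$, which is a polynomial times a Gaussian in the loop momenta.
When the chart is changed, this form changes by a total derivative. We say that the measure {\it descends} if these local forms can be corrected by total derivatives
so as to give one holomorphic form on $S_g$. The natural setting for this question is that of Felder, Kazhdan and Polishchuk \cite{FKP-Heis}:
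polynomials times the Gaussian form the sheaf of Heisenberg coinvariants of ten free bosons, and total derivatives are defined by its projective connection.

In genus $2$ the superperiod map gives a projection $\cS_2\to S_2$, and the measure descends to the modular form of D'Hoker and Phong \cite{DP-two}.
Modular forms meant to play the same role in higher genus were proposed in \cite{CDG} and \cite{Grush}.
However, Witten \cite[App.\ C]{Witten} showed that in genus $3$ the push-forward under the superperiod map has a pole on the hyperelliptic locus
(see \cite{DFS} for a description of this push-forward), and for $g\ge 4$ the superperiod map does not factor through the Jacobian locus (see \cite{FKP-per}, \cite{Shen}).
In fact, there is no projection $\cS_g\to S_g$ for $g\ge 3$. This was proved by Donagi and Witten \cite{DW} for $g\ge 5$, by Donagi and Noja \cite{DN} for $g=4$,
and by Corr\^ea, Donagi and Noja \cite{CDN} in general. These theorems are about the space, and they leave the question about the measure open:
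total derivatives depending on the loop momenta give much more freedom than a choice of projection.

Our main result is that {\it the superstring measure descends if and only if $g\le 3$} (Theorem \ref{main-thm}).
Thus, in genus $3$ there is a holomorphic modular invariant measure even though there is no projection. The hyperelliptic pole is removed by a total derivative,
at the price of terms of degree at most $4$ in the loop momenta. For $g\ge 4$ there is no such measure, whatever its degree in the loop momenta and its behavior at infinity.
For $g\ge 5$ the obstruction is concentrated at one point of the Satake compactification (Theorem \ref{cusp-thm}), and it persists for every linear combination
of even spin structures which is not a multiple of their sum (Corollary \ref{GSO-cor}). We make no claim about the sum itself, which is expected to vanish, or about amplitudes with external states.

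The obstruction comes from integrals over small tori around totally degenerate curves (in physical terms, from unitarity cuts along tachyon lines).
By a version of the Koecher principle, the ratio of a holomorphic measure to the Mumford form extends to the boundary. Its lowest Taylor coefficients are then
governed by systems of disjoint cycles in the dual graph, for the same reason that fields of weight $1/2$ are free fermions (cf.\ \cite{GS}).
Since the superstring does not have the tachyon of the bosonic string, systems of at most $g-2$ cycles contribute zero (Proposition \ref{vanishing-prop}).
For $g\ge 5$ there is a four-valent graph which carries no other systems, while the corresponding integral of the superstring measure is
a product of residues of four-point amplitudes of \cite{NS}, and is not zero. In genus $4$ the same integrals force the existence of a Siegel modular form of weight $(8,8,8,2)$,
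which is excluded by a theorem of Weissauer.

Here is the plan of the paper. In Sec.\ \ref{measures-sec} we give the definitions and state the results. In Sec.\ \ref{cusp-sec} we study an arbitrary holomorphic measure near
totally degenerate curves. In Sec.\ \ref{periods-sec} we compare it with the superstring measure and settle the case $g\ge 5$.
Sections \ref{genus4-sec} and \ref{genus3-sec} deal with genus $4$ and genus $3$. In appendix \ref{regular-app} we check that a certain sequence of quadrics is regular, and
in appendix \ref{field-app} we construct a modular vector field used in genus $3$.

\bigskip

\noindent
{\it Conventions}. We use classical topology, and $g\ge 2$. The stack $\cS_g$ is the component corresponding to even spin structures, and $\NN$ is the ideal generated by odd functions.
We write NS for Neveu-Schwarz. We denote by $\bH_g$ the Siegel space, by $E$ the Hodge bundle, and we set $\la=\det E$. The letter $\ka$, with or without indices, stands for a nonzero constant.

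\section{Chiral measures}\label{measures-sec}

\subsection{The Fock bundle}\label{Fock-sec}

Let $V=\C^{10}$, with the standard bilinear form. For {\it loop momenta} $p=(p_1,\ldots,p_g)\in V^g$ and $\tau\in\bH_g$ we set
$$Q=(p_i\cdot p_j), \qquad \be(\tau)=\exp(\pi i\tr(\tau Q)).$$
The functions $F\be(\tau)$, where $F$ is a polynomial in $p$, form a bundle $\FF$ over $\bH_g$, filtered by the degree of $F$. Differentiation at fixed $p$ is a flat connection $d$ on $\FF$.
The fibers of $\FF$ are subspaces of the Schwartz space of $(\R^{10})^g$, and the tenth tensor power $\rho$ of the Weil representation makes $(\FF,d)$ equivariant under $\Sp_{2g}(\R)$.
Explicitly (see \cite{KV}),
\begin{equation}\label{Weil-eq}
\rho(\ga)\bigl(F\be(\tau)\bigr)=\det(J_\ga)^{-5}\cdot(\exp(\De_\ga)F)(J_\ga^{-1}p)\cdot\be(\ga\tau).
\end{equation}
Here $J_\ga=J_\ga(\tau)$ is the usual $g\times g$ factor of automorphy, and $\De_\ga=\De_\ga(\tau)$ is a linear combination of the operators $\pa_{p_i}\cdot\pa_{p_j}$,
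which is zero for $\ga$ in the Siegel parabolic subgroup. In terms of \cite[Sec.\ 3.5]{FKP-Heis}, $\FF\ot\la^5$ is the tenth tensor power of the Fock module of the Hodge Lagrangian,
and $d$ is its projective connection.

Let $\TT$ be the Torelli space of curves with a symplectic basis of homology, and let $G=\Ga_g(1,2)\sub\Sp_{2g}(\Z)$ be the stabilizer of the zero characteristic $\de_0$.
Up to the generic automorphism of a spin structure, $S_g=G\backslash\TT$.

\begin{definition}
A {\it chiral measure} is a $G$-invariant holomorphic section $\nu$ of $\Om^{3g-3}_\TT\ot\FF$. A local section of this sheaf is a {\it total derivative} if it is $d$ of a local section of
$\Om^{3g-4}_\TT\ot\FF$.
\end{definition}

Let $\phi$ be the Mumford form. It is a nowhere vanishing top form on $\TT$ of weight $-13$, with poles of order exactly $2$ along the boundary of $\ov{\MM}_g$ (see \cite{Mumford}, \cite{BK}).
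We always write
$$\nu=P\,\phi\,\be(\tau).$$
Then $P$ is a holomorphic function on $\TT\times V^g$, polynomial in $p$, and the invariance means that
\begin{equation}\label{P-modular-eq}
P(\ga C,p)=\det(J_\ga)^8\cdot(\exp(\De_\ga)P)(C,J_\ga^{-1}p), \qquad \ga\in G.
\end{equation}
If $P$ does not depend on $p$, this is the usual notion of a modular form of weight $8$.

\subsection{The superstring measure}\label{string-sec}

Away from the theta-null divisor, a supercurve with a symplectic basis of homology has a normalized basis of differentials and a superperiod matrix $\Om$ (see \cite{FKP-per}).
This basis gives a generator ${\mathbf s}$ of the line bundle $\Ber_1=\Ber R\pi_*\om$. Let $\psi$ be the image of ${\mathbf s}^5$ under the super Mumford isomorphism.
By \cite[Thm.\ B]{FKP-stable}, the latter extends to the moduli space of stable supercurves as an isomorphism
\begin{equation}\label{Mumford-eq}
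\Ber_1^5\simeq \om_{\ov{\cS}_g}(2\De_{NS}+\De_R).
\end{equation}
The chiral superstring integrand is $\psi\,\be(\Om)$. It is modular invariant by \eqref{Weil-eq}.

Given local coordinates $(x|\xi)$ on $\cS_g$, we expand $\be(\Om)$ in the nilpotent matrix $\Om-\tau(x)$ and take the Berezin integral,
$$\mu=\int_\xi\psi\,\be(\Om).$$
This is a local section of $\Om^{3g-3}_\TT\ot\FF$ of degree $\le g-1$ in $Q$.
The projections defined by two coordinate systems on the same open set differ by $\exp(v)$ for a nilpotent even vector field $v$.
So the two integrands differ by a Lie derivative along $v$, and the two forms $\mu$ differ by a total derivative on this open set.

\begin{definition}
A section $\nu$ of $\Om^{3g-3}_\TT\ot\FF$ {\it represents the superstring measure} if $\nu-\mu$ is a total derivative near each point of a dense open subset of its domain.
The superstring measure {\it descends} if it is represented by a chiral measure.
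\end{definition}

\subsection{Descent: statements of the main results}

\begin{theorem}\label{main-thm}
The superstring measure of genus $g\ge 2$ descends if and only if $g\le 3$. For $g=3$ it is represented by a chiral measure of degree $\le 4$ in $p$.
\end{theorem}

Passing to a finite covering of $S_g$ changes nothing, since one can take the trace. For $g\ge 5$ there is a stronger local statement. Set
$$\TT(y)=\{C\in\TT \ |\ \im\tau[c]>y \text{ for all } c\in\Z^g\setminus 0\},$$
where $\tau[c]=c^t\tau c$. Let $G_\infty\sub G$ be the Siegel parabolic subgroup. It is generated by $\GL_g(\Z)$ and by translations of $\tau$ by integer matrices with even diagonal.
The quotients $G_\infty\backslash\TT(y)$ are the traces on $S_g$ of small neighborhoods of one point of the Satake compactification, the NS cusp.

\begin{theorem}\label{cusp-thm}
Let $g\ge 5$ and $y>0$. Then no $G_\infty$-invariant holomorphic section of $\Om^{3g-3}_\TT\ot\FF$ over $\TT(y)$ represents the superstring measure.
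\end{theorem}

In particular, it does not help to allow poles along the theta-null divisor, which does not meet $\TT(y)$ for large $y$.
Replacing $\de_0$ with another even characteristic $\de$, we get local forms $\mu[\de]$ on $\TT$. The group $\Sp_{2g}(\Z)$ permutes them, up to total derivatives.

\begin{cor}\label{GSO-cor}
Let $g\ge 5$, and let $(n_\de)$ be complex numbers which are not all equal. Then $\sum_\de n_\de\mu[\de]$ is not represented by a holomorphic section of $\Om^{3g-3}_\TT\ot\FF$
invariant under a subgroup of finite index in $\Sp_{2g}(\Z)$.
\end{cor}

The case $g=2$ of Theorem \ref{main-thm} is due to D'Hoker and Phong \cite{DP-two}: it is enough to use the entries of $\Om$ as even coordinates. From now on $g\ge 3$.

\subsection{Total derivatives}

Let $t_1,\ldots,t_n$, $n=3g-3$, be coordinates in a polydisc $D$, which is a chart of $S_g$ or of its compactification. Assume that $d\tau$ is meromorphic on $D$, and let $\bK$
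be the field of meromorphic functions on $D$. Consider the commuting operators
$$\nabla_j=\pa_{t_j}+h_j, \qquad h_j=\pi i\tr(Q\,\pa_{t_j}\tau),$$
on $\bK[p]$. The form $F\be(\tau)dt_1\ldots dt_n$ is a total derivative if and only if $F=\sum_j\nabla_j\eta_j$ for some polynomials $\eta_j$ with holomorphic coefficients.
The next lemma allows us to carry such an identity from the interior to the boundary.

\begin{lemma}\label{exact-lem}
Suppose that $F\in\bK[p]$ and that $F\be(\tau)dt_1\ldots dt_n$ is a total derivative near some point. Then $F=\sum_j\nabla_j\eta_j$ with $\eta_j\in\bK[p]$ and $\deg\eta_j\le\deg F-2$.
In particular, if $F$ does not depend on $p$ then $F=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{regular-lem}, the quadrics $h_j$ form a regular sequence in $\bK[p]$. Hence, the same is true over the field $\bK'\supset\bK$ of meromorphic germs at the given point.
Write $F=\sum\nabla_j\eta_j$ over $\bK'$, with $m=\max\deg\eta_j$ minimal, and let $\ov{\eta}_j$ be the components of degree $m$. If $\sum h_j\ov{\eta}_j=0$, then
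$\ov{\eta}_j=\sum_k h_k\zeta_{jk}$ with $\zeta_{jk}=-\zeta_{kj}$, and replacing $\eta_j$ with $\eta_j-\sum_k\nabla_k\zeta_{jk}$ we lower $m$.
Thus, the top component of $F$ lies in the ideal $(h_1,\ldots,h_n)$. This is a linear condition, so it holds already over $\bK$.
Therefore, we can lower the degree of $F$ by subtracting a sum $\sum\nabla_j\eta'_j$ with $\eta'_j\in\bK[p]$ of degree $\deg F-2$, and conclude by induction.
\end{proof}

\section{Chiral measures near the cusp}\label{cusp-sec}

In this section $\nu=P\phi\,\be(\tau)$ is any $G_\infty$-invariant holomorphic section over $\TT(y)$. We can assume that $y$ is large.

\subsection{Plumbing coordinates}

Let $\La$ be the lattice spanned by the $A$-cycles $a_1,\ldots,a_g$. We view $p$ as a homomorphism $\La\to V$, and $\tau$ as an element of $\Sym^2\La_\C$.
A {\it marked graph} is a connected graph $\Ga$, with all valences $\ge 3$, together with an isomorphism $H^1(\Ga,\Z)\simeq\La$.
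Each oriented edge $e$ gives an element $a_e\in\La$ and a momentum $\ell_e=p(a_e)$.

To each vertex of $\Ga$ we attach a copy of $\bP^{1|1}$ with an NS puncture $(z_a|\theta_a)$ for each adjacent half-edge $a$. Near the puncture we use the superconformal coordinates
$(z-z_a-\theta\theta_a|\theta-\theta_a)$, and at infinity we use $(-1/z|\theta/z)$. For each edge $e$ we glue the two corresponding coordinate discs by
$$zw=-t_e^2, \qquad z\eta=t_e\theta, \qquad w\theta=-t_e\eta, \qquad \theta\eta=0.$$
The parameters $t_e$ and the moduli of the punctured lines form a chart of $\ov{\cS}_g$, in which $\De_{NS}$ is given by $\prod t_e=0$ (see \cite{FKP-stable}).
We call it, as well as its bosonization, the {\it chart of $\Ga$}. The underlying curve depends only on the squares $t_e^2$, and the spin structure at $t=0$ has no sections.
For $t_e\ne 0$ we choose $B$-cycles so that the spin structure is $\de_0$. Then
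\begin{equation}\label{tau-log-eq}
\tau=\frac{1}{\pi i}\sum_e\log(t_e)\,a_e\ot a_e+(\text{a holomorphic matrix, even in each } t_e).
\end{equation}
For small nonzero $t_e$ we are in $\TT(y)$, and $P$ is a single-valued function.

\subsection{Koecher principle}

\begin{lemma}\label{Koecher-lem}
In the chart of any marked graph, $P$ extends holomorphically across the boundary near $t=0$.
\end{lemma}

\begin{proof}
By \eqref{P-modular-eq}, each homogeneous component $P_m$ of $P$ is a $G_\infty$-invariant section of $\Sym^m(E\ot V)^\vee$.
The Hodge metric on this bundle is seminegative, so $\log\|P_m\|$ is plurisubharmonic. The maximum of its finitely many translates is
invariant under the Siegel parabolic subgroup of $\Sp_{2g}(\Z)$. So it is a plurisubharmonic function on $U\cap\MM_g$, where $U$ is a neighborhood of the $0$-dimensional cusp in the Satake
closure of $\MM_g$. Since $g\ge 3$, the complement to $\MM_g$ in this closure has codimension $2$.
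By \cite{GR}, a plurisubharmonic function defined outside an analytic subset of codimension $\ge 2$ in a normal complex space is locally bounded above.
Applying this to the normalization of $U$, we see that $\|P_m\|$ is bounded near the cusp. By \eqref{tau-log-eq}, the coefficients of $P_m$ grow at most like powers of $\log|t_e|$, so their singularities are removable.
\end{proof}

Note that the same argument works for the chart of any graph obtained from $\Ga$ by splitting vertices, that is, at all points of the closure of the stratum $t=0$.

\subsection{Coefficients attached to frames}

We have a decomposition
$$P=\sum_{\eps\in\Hom(\La,\Z/2)}P^\eps,$$
where $P^\eps$ is multiplied by $(-1)^{\eps(a)}$ under the translation $\tau\mapsto\tau+a\ot a$. Let us call an edge $e$ {\it odd} (for $\eps$) if $\eps(a_e)=1$.
By \eqref{tau-log-eq} and Lemma \ref{Koecher-lem}, $P^\eps$ is the product of the $t_e$ over odd edges and of a holomorphic function which is even in each $t_e$.

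A {\it frame of rank $r$} is a set $c=\{\pm c_1,\ldots,\pm c_r\}\sub\La^\vee$, where $c_1,\ldots,c_r$ is a part of a basis ($r=0$ is allowed). We set
$$\eps(c)=\sum_j c_j \bmod 2, \qquad \be_c=\exp\bigl(\pi i\sum_j\tau[c_j]\bigr).$$
A marked graph is {\it adapted} to $c$ if the classes $c_j\in H_1(\Ga,\Z)$ are represented by pairwise disjoint simple cycles.
The {\it standard} frame of rank $r$ consists of the first $r$ vectors of the basis dual to $(a_i)$.

\begin{prop}\label{frame-prop}
For each frame $c$ there is a polynomial $P_c$ on $V^g$ with the following property. In the chart of any marked graph adapted to $c$, the function $P^{\eps(c)}/\be_c$ is holomorphic, and
its restriction to $t=0$ is equal to $P_c$. The assignment $c\mapsto P_c$ is $\GL(\La)$-equivariant.
\end{prop}

\begin{proof}
Let $\Ga$ be adapted to $c$. Then $\sum_j c_j(a_e)^2$ is $1$ for odd edges and $0$ for the others. Hence, $\be_c$ is a unit times the product of the $t_e$ over odd edges, and
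$P^{\eps(c)}/\be_c$ is holomorphic. This ratio does not depend on the choice of $B$-cycles. Every graph obtained from $\Ga$ by splitting vertices is again adapted to $c$.
So the ratio restricts to a holomorphic function on the compact closure $\prod_v\ov{\MM}_{0,n_v}$ of the stratum of $\Ga$. It is therefore a constant polynomial $P_{c,\Ga}$, and
this polynomial does not change when a vertex is split.

It remains to connect any two adapted graphs by splittings and contractions within the class of adapted graphs. Contract each cycle $c_j$ to a loop, separate this loop by a bridge,
and contract a spanning tree of the rest. We get a {\it flower}: a central vertex with $g-r$ loops and with $r$ bridges ending in loops.
A flower is determined by a basis $(a'_i)$ of $\La$ with $c_j(a'_i)=\de_{ij}$. Any two such bases are related by sign changes, which do not change the flower, and by the moves
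$a'_i\mapsto a'_i\pm a'_k$ with $k>r$, $i\ne k$. To realize such a move, first contract the $i$th bridge if $i\le r$. Then split off one end of each of the loops $i$ and $k$.
The new edge has class $a'_i\pm a'_k$, and it becomes a loop after we contract the edge $i$. Finally, restore the bridge if $i\le r$. All the graphs involved are adapted to $c$.

The equivariance follows from \eqref{P-modular-eq}.
\end{proof}

\subsection{Four-valent graphs}\label{4-valent-sec}

Let $\Ga$ be a four-valent marked graph. We number the half-edges at each vertex $v$ and put the punctures at
$$(0|\theta_1), \qquad (x|\theta_2), \qquad (1|0), \qquad \infty.$$
So the coordinates in the chart of $\Ga$ are $(t_e,x_v|\theta_{v,1},\theta_{v,2})$. We number the pairings $12|34$, $23|14$, $13|24$ by $j=1,2,3$, and set
$$f_1(x)=\frac{1}{x}, \qquad f_2(x)=\frac{1}{1-x}, \qquad f_3(x)=1.$$
A choice $\pi$ of a pairing $\pi(v)$ at each vertex gives a trivalent graph $\Ga_\pi$, obtained by splitting the vertices. The edges of $\Ga$ form disjoint cycles in $\Ga_\pi$, and we
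denote by $c(\pi)$ the corresponding frame.

\begin{lemma}\label{Wick-lem}
The coefficient of $\prod_e t_e$ in $P$ is equal to
$$\sum_\pi\ka_\pi P_{c(\pi)}\prod_v f_{\pi(v)}(x_v).$$
\end{lemma}

\begin{proof}
Near $x_v=0$ the punctures $1$ and $2$ lie on a bubble, attached by a node with parameter $x_v^{1/2}$. Passing to the coordinate of the bubble, we get
$\prod t_e=x_v\prod t'_e$, where $t'_e$ are the parameters of the old edges in the chart of the split graph. By Lemma \ref{Koecher-lem}, our coefficient has at most a simple pole at $x_v=0$.
The same holds at $x_v=1$. Near $x_v=\infty$ the inversion $z\mapsto -1/z$ contributes an additional factor $x_v$, so the coefficient is bounded there.
Hence, it is a linear combination of the products $\prod_v f_{\pi(v)}(x_v)$. Up to a nonzero constant, the coefficient of such a product is
the coefficient of $\prod t'_e$ in $P$ in the chart of $\Ga_\pi$. Since $\Ga_\pi$ is adapted to $c(\pi)$, it remains to apply Proposition \ref{frame-prop}.
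\end{proof}

\section{Periods of the superstring measure}\label{periods-sec}

\subsection{Leading terms}

We keep the notation of Sec.\ \ref{4-valent-sec}. At a vertex $v$, let $k_1,\ldots,k_4$ be the outgoing momenta, so that $\sum k_a=0$. Set
$$\si_1=k_1\cdot k_2, \qquad \si_2=k_2\cdot k_3, \qquad \si_3=k_1\cdot k_3, \qquad U_v=x^{\si_1}(1-x)^{\si_2}.$$
The following formulas are the factorization property of string integrands. We include the argument in the form we need (cf.\ \cite[Thm.\ C]{FKP-stable} and \cite[Sec.\ 3]{FKP-bd}).

\begin{lemma}\label{leading-lem}
(i) In the chart of any marked graph one has
$$\be(\Om)=\prod_e t_e^{\ell_e^2}\cdot\exp(\tr(\Om'Q))$$
with $\Om'$ holomorphic. If $\Ga$ is four-valent, then the restriction of the last factor to $t=0$ is
$$\zeta(p)\prod_v(x_v-\theta_{v,2}\theta_{v,1})^{\si_{v,1}}(1-x_v)^{\si_{v,2}},$$
where $\zeta(p)\neq 0$ does not depend on the moduli.

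\noindent
(ii) If $\Ga$ is four-valent, then
$$\psi=(\ka+O(t))\prod_e\frac{dt_e}{t_e^2}\prod_v[dx_v|d\theta_{v,1}d\theta_{v,2}], \qquad \phi=(\ka'+O(t^2))\prod_e\frac{dt_e}{t_e^3}\prod_v dx_v.$$
\end{lemma}

\begin{proof}
(i) Since the spin structure at $t=0$ has no sections, $\pi_*\om$ is locally free and the normalized differentials form its basis on the whole chart (see \cite[Sec.\ 3]{FKP-bd}).
Let $X$ be a multivalued primitive of the $V$-valued differential with $A$-periods $2\pi ip$. By the Laurent expansion, on the neck of $e$ we have
$$X=\pm\ell_e\log z+X_1(z|\theta)+X_2(w|\eta),$$
where $X_1$ and $X_2$ are holomorphic on the discs and depend holomorphically on the moduli. Thus, crossing the neck contributes $\pm\ell_e\log(-t_e^2)$ to the $B$-periods, and all other
contributions are holomorphic. At $t=0$ the restriction of $X$ to a component is $\sum_a k_a\log(z-z_a-\theta\theta_a)$, up to a constant. Summing its regular parts at the punctures, we get
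$$2\pi i\tr(\Om Q)=\sum_e\ell_e^2\log(-t_e^2)+\sum_v\sum_{a\ne b}k_a\cdot k_b\log(z_a-z_b-\theta_a\theta_b)+O(t).$$
Here punctures at infinity are omitted, and the choice of branches accounts for $\zeta(p)$.

\noindent
(ii) Since ${\mathbf s}$ generates $\Ber_1$, by \eqref{Mumford-eq}, the formula for $\psi$ holds with an invertible function $u(x|\theta)$ in place of $\ka$.
Up to a constant, $[dx|d\theta_1d\theta_2]$ is the quotient of $\prod_a[dz_a|d\theta_a]$ by the Haar measure of $\OSp(1|2)$, and the product of $\prod_a[dz_a|d\theta_a]$ with $\prod dt_e/t_e^2$
is invariant under this group. So we can view $u$ as an invariant function on the product of the configuration spaces of four points in $\bP^{1|1}$.
Let two punctures collide, say at $(0|0)$ and at $(z_a|\theta_a)=(t^2|t\xi)$. Then $t$ is the parameter of the new node, $\xi$ is the odd modulus of the bubble, and the old parameters acquire a factor $t$
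for each of the two punctures. Since $[dz_a|d\theta_a]=2[dt|d\xi]$, our reference measure has a double pole in $t$, just as $\psi$ does.
Hence, $u=u_0(z_a)+\theta_au_1(z_a)$ is regular in $(t|\xi)$, which forces $u_0$ and $u_1$ to be regular at $z_a=0$.
By Hartogs' theorem, $u$ extends to a power of $\bP^{1|1}$, so it is constant. The proof for $\phi$ is the same.
\end{proof}

\subsection{Period relations}

Now assume that $\nu$ is a $G_\infty$-invariant holomorphic section over $\TT(y)$ representing the superstring measure. If $\si_{v,1}\in\Z$, we set
$$I_{v,j}=\Res_{x=0}f_j(x)U_v\,dx.$$

\begin{prop}\label{period-prop}
Let $\Ga$ be a four-valent marked graph, let $\eps\in\Hom(\La,\Z/2)$, and let $P_{\Ga,\eps}$ be the coefficient in $P$ of the product of the $t_e$ over odd edges.
Assume that $\ell_e^2=1$ for odd edges, $\ell_e^2=2$ for the other edges, and $\si_{v,1}\in\Z$ for all $v$. Then
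$$\Res_{x=0}\Bigl(P_{\Ga,\eps}\prod_vU_v\,dx_v\Bigr)=\begin{cases}\ka_\Ga\prod_v\si_{v,1}I_{v,1} & \text{if all edges are odd},\\ 0 & \text{otherwise}.\end{cases}$$
\end{prop}

\begin{proof}
Let $\Ga'$ be the trivalent graph obtained by splitting each vertex according to $12|34$. Its chart is a polydisc $D$, whose coordinates are the parameters of the edges.
The new edges carry momenta $k_1+k_2$, so $\ell_e^2\in\Z$ for all edges of $\Ga'$. Therefore, for our $p$ the functions $\be(\Om)$ and $\be(\tau)$ are single-valued and meromorphic in this chart.

Let $\mu'$ be the form $\mu$ computed in the chart of $\Ga'$. By Lemmas \ref{Koecher-lem} and \ref{leading-lem}(i), the coefficients of $\nu-\mu'$ are meromorphic on $D$, with poles only on the boundary.
By Lemma \ref{exact-lem}, after we substitute our $p$, the form $\nu-\mu'$ becomes the differential of a meromorphic form on $D$.
We can choose a small torus $T=\{|t'_e|=r_e\}$ avoiding the poles of the latter form, by making one monomial of its denominator dominate.
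Hence, $\int_T\nu=\int_T\mu'$. This holds for all small tori, since they are homologous in the complement to the boundary.

Such a torus covers a torus $\{|t_e|=\text{const},\ |x_v|=\text{const}\}$ in the chart of $\Ga$. By Sec.\ \ref{string-sec}, we may compute the integral of $\mu'$ using the coordinates of this chart.
We first take residues in the $t_e$, using Lemma \ref{leading-lem}. The form $\phi\,\be(\tau)$ is $\prod t_e^{\ell_e^2-3}dt_e$ times an expression which is even in each $t_e$.
So the residue of $\nu$ is $\ka'\zeta(p)P_{\Ga,\eps}\prod U_vdx_v$. On the other hand, $\psi\,\be(\Om)$ is $\prod t_e^{\ell_e^2-2}dt_e$ times a holomorphic expression.
Its residue is zero if $\ell_e^2=2$ for some $e$. Otherwise, it is $\ka\zeta(p)$ times the product of the Berezin integrals
$$\int_{\theta_1,\theta_2}(x-\theta_2\theta_1)^{\si_1}(1-x)^{\si_2}[dx|d\theta_1d\theta_2]=\pm\si_1f_1(x)U_v\,dx.$$
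It remains to take residues in the $x_v$.
\end{proof}

Combining this with Lemma \ref{Wick-lem}, we get
\begin{equation}\label{main-relation-eq}
\sum_\pi\ka_\pi P_{c(\pi)}(p)\prod_vI_{v,\pi(v)}=\ka_\Ga\prod_v\si_{v,1}I_{v,1},
\end{equation}
whenever all $\ell_e^2=1$ and all $\si_{v,1}\in\Z$. (Since all valences are even, there is an $\eps$ for which all edges are odd.)

\begin{prop}\label{vanishing-prop}
(i) Let $c$ be the standard frame of rank $r<g$. Then $P_c$ is invariant under $p_i\mapsto p_i+zp_k$, for $k>r$, $i\neq k$, $z\in\C$, and $P_c$ vanishes on the hypersurface $p_g^2=2$.

\noindent
(ii) One has $P_c=0$ for every frame $c$ of rank $\le g-2$.
\end{prop}

\begin{proof}
(i) For $z\in\Z$ the invariance holds by Proposition \ref{frame-prop}, and it extends to all $z$ since $P_c$ is a polynomial.

Let $\Ga$ be a circle with $g-1$ vertices and with a loop at each vertex. We mark it so that the loops give $a_1,\ldots,a_{g-1}$ and the edges of the circle give $a_g$.
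At each vertex we give the numbers $1$ and $2$ to the ends of the loop. This graph is adapted to $c$. Note that $\be_c$ is the value of $\be(\tau)$ when $p_1,\ldots,p_r$ are orthonormal and the other $p_i$ are zero.
So Proposition \ref{frame-prop} and Lemma \ref{leading-lem}(i) give
$P_{\Ga,\eps(c)}=\ka P_c\prod_{i\le r}x_i^{-1}$.
Let $W\sub V^g$ be the product of quadrics
$$p_i^2=1 \ \text{ for } i\le r, \qquad p_i^2=2 \ \text{ for } i>r.$$
At the $i$th vertex we have $\si_1=-p_i^2$ and $\si_2=\pm p_i\cdot p_g$. Thus, Proposition \ref{period-prop} applies to every $p\in W$ and gives
$$0=P_c\prod_{i<g}\Res_{x=0}\,x^{-2}(1-x)^{\pm p_i\cdot p_g}dx=\pm P_c\prod_{i<g}p_i\cdot p_g.$$
Since $W$ is irreducible, $P_c$ vanishes on $W$. Finally, any $p$ with $p_g^2=2$ can be moved into $W$ by the transformations $p_i\mapsto p_i+z_ip_g$.

\noindent
(ii) We can assume that $c$ is standard. A general $p$ can be moved to the hypersurface $p_g^2=2$ by the transformation $p_g\mapsto p_g+zp_{g-1}$, which preserves $P_c$ since $g-1>r$.
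\end{proof}

\subsection{The case $g\ge 5$}

\begin{proof}[Proof of Theorem \ref{cusp-thm}]
Suppose that such a section exists. Let $\Ga$ be the graph with the set of vertices $\Z/(g-1)$ and with edges from $i$ to $i+1$ and from $i$ to $i+2$, for each $i$.
It is four-valent, with $2g-2$ edges. Since $g-1\ge 4$, it has no loops, and there is only one edge between $0$ and $1$. Hence, in any decomposition of $\Ga$ into closed paths
without common edges, all paths have length $\ge 2$ and one has length $\ge 3$. This means that all the frames $c(\pi)$ have rank $\le g-2$.
By Proposition \ref{vanishing-prop}(ii), the left-hand side of \eqref{main-relation-eq} is zero.

Now choose an Euler circuit in $\Ga$ and a vector $w\in V$ with $w^2=1$. Let $p$ be such that every edge carries the momentum $w$ in the direction of the circuit.
Number the half-edges so that at each vertex the circuit passes from $1$ to $2$. Then $\si_{v,1}=-1$ and $I_{v,1}=-\si_{v,2}=\pm 1$.
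So the right-hand side of \eqref{main-relation-eq} is $\pm\ka_\Ga\neq 0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{GSO-cor}]
By averaging, we can assume that the representing section is invariant under $\Ga_g(2)$. The vectors $(n_\de)$ for which such a section exists form a subrepresentation of the
permutation representation of $\Sp_{2g}(\Z/2)$ on even characteristics. This action is doubly transitive, so the vectors with $\sum n_\de=0$ form an irreducible complement to the constants.
Thus, if the corollary fails, then $\mu-\mu^0$ is represented, where $\mu^0$ is the average of the $2^g$ translates of $\mu=\mu[\de_0]$ under integer translations of $\tau$.
Averaging again, we can make the representing section $G_\infty$-invariant.

In the chart of a marked graph, $\mu^0/\phi\,\be(\tau)$ can be taken to be even in each $t_e$. So if $\ell_e^2$ is odd for some edge, the integral of $\mu^0$ over a torus is zero.
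Hence, Proposition \ref{period-prop} remains true for $\eps\ne 0$. The proof of Theorem \ref{cusp-thm} uses only frames of positive rank, and therefore only this case.
\end{proof}

\section{Genus $4$}\label{genus4-sec}

In this section $g=4$, and we assume that a chiral measure $P\phi\,\be(\tau)$ represents the superstring measure. Averaging over the compact group $O(10)$, we can assume that $P$ is
a polynomial in $Q$. Note that every symmetric $4\times 4$ matrix occurs as $Q$.

Recall that the space of polynomials on symmetric $n\times n$ matrices is the multiplicity free sum of the $\GL_n$-modules with highest weights $2\alpha$, where $\alpha$ runs over partitions with $\le n$ parts.
We call $\alpha$ the {\it type}. Let the {\it order} of a polynomial be the maximal degree of its restrictions to lines whose direction is a matrix of rank one.
A highest weight vector of type $\alpha$ is a product of $\alpha_1$ principal minors. So the polynomials of order $\le m$ form the sum of the types with $\alpha_1\le m$.
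In particular, polynomials of order $\le 1$ are linear combinations of minors.

\subsection{The coefficient of rank $3$}

Let $c$ be the standard frame of rank $3$. By Proposition \ref{vanishing-prop}(i), we can write
$$P_c=R(s,K)=\sum_j s^jR_j(K),$$
where $s=p_4^2$, and $K$ is the Gram matrix of the projections of $p_1,p_2,p_3$ to $p_4^\perp$:
$$K_{ij}=Q_{ij}-Q_{i4}Q_{j4}/s.$$
Restricting to $Q_{14}=Q_{24}=Q_{34}=0$, we see that $R$ is a polynomial. The term $s^jR_j(K)$ is the component of $P_c$ of degree $2j$ in $p_4$. So it is a polynomial in $Q$, which means that
$R_j$ has order $\le j$. Furthermore, $R$ is invariant under signed permutations of $p_1,p_2,p_3$, and
\begin{equation}\label{s=2-eq}
R(2,K)=0.
\end{equation}

\begin{lemma}\label{cube-lem}
If $R$ has degree $\le 3$ in $s$, then $R=\ka(s-2)^3$.
\end{lemma}

\begin{proof}
{\bf Step 1}. Let $\Ga$ be a triangle with doubled edges. The only $\pi$ with $c(\pi)$ of rank $\ge 3$ is the one that gives the three digons, and we number the half-edges so that it is the pairing $1$ at each vertex.
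We mark $\Ga$ so that the edges of the $i$th digon carry the momenta $p_i$ and $p_4-p_i$. The conditions $\ell_e^2=1$ mean that $p_i^2=1$ and $p_i\cdot p_4=s/2$.
Thus, $K_{ii}=1-s/4$, while $s$ and the $K_{ij}$ with $i\ne j$ are free, and $\si_{v,1}=s/2-1$. If $\si_{v,1}=-N$ is a negative integer, then $I_{v,1}=\pm\binom{\si_{v,2}}{N}$ is generically nonzero, and
\eqref{main-relation-eq} gives $\ka_\pi R=\ka_\Ga(s/2-1)^3$. These points are Zariski dense, so the polynomial $R'=R-\ka(s-2)^3$, where $\ka=\ka_\Ga/8\ka_\pi$, satisfies
\begin{equation}\label{triangle-eq}
R'(s,K)=0 \quad\text{ if }\quad K_{11}=K_{22}=K_{33}=1-s/4.
\end{equation}

\medskip

\noindent
{\bf Step 2}. Now take two vertices joined by four edges, and insert into the fourth edge a vertex with a loop. Let $k_1,\ldots,k_4$ be the momenta of the four strands and $k$ the momentum of the loop,
all of square $1$. Set
$$l_1=k_1+k_2, \quad l_2=k_2+k_3, \quad l_3=k_1+k_3, \quad s_j=l_j^2=2+2\si_j, \quad b_j=k\cdot l_j.$$
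The parameters $\si_j$ and $b_j$ are subject only to the relation $\si_1+\si_2+\si_3=-1$. There are three choices of $\pi$ with $c(\pi)$ of rank $\ge 3$: the loop closes up, and the same pairing $j$ is used at the two other vertices.
Let $R^{(j)}$ be the corresponding value of $R$. It is taken at a point with
$$s=s_j, \qquad K_{11}=K_{22}=1-s_j/4, \qquad K_{33}=1-b_j^2/s_j.$$
For $j=1$, where $(p_1,p_2,p_3,p_4)=(k_1,k_3,k,l_1)$, the remaining entries are determined by
$$s_3/2=K_{11}+K_{12}, \quad s_2/2=K_{11}-K_{12}, \quad b_3=K_{23}+K_{13}, \quad b_2=K_{23}-K_{13}.$$
Since $dU_v$ and $d(xU_v)$ have no residues, we have $\si_1I_{v,1}=\si_2I_{v,2}=-\si_3I_{v,3}$. So, using Zariski density as before, we deduce from \eqref{main-relation-eq} that
$\sum_j\ka_jR^{(j)}/\si_j^2$ is constant. Hence, $\sum_j\ka_jR'^{(j)}/\si_j^2$ does not depend on the $b_j$. By \eqref{triangle-eq}, $R'^{(j)}$ vanishes when $b_j=s_j/2$. Therefore,
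\begin{equation}\label{banana-eq}
\sum_j\ka_jR'^{(j)}/\si_j^2=0.
\end{equation}
Let $\Pi$ be the hyperplane $K_{11}=K_{22}$. We restrict $R'$ to $\Pi$ by setting $s=4-4K_{11}$. It follows from \eqref{banana-eq} that $R'|_\Pi$ is divisible by $(s-2)^2$, and that it vanishes on the subspace
$$\Pi_0=\{K\in\Pi \ |\ K_{23}=K_{11},\ K_{13}=K_{12}\},$$
which corresponds to $b_2=s_2/2$, $b_3=s_3/2$.

\medskip

\noindent
{\bf Step 3}. The constant term of $R'$ in $s$ does not depend on $K$, so it is zero by \eqref{triangle-eq}. Hence, by \eqref{s=2-eq},
$$R'=s(s-2)(g_1+sg_2)=-2g_1s+(g_1-2g_2)s^2+g_2s^3.$$
Thus, $g_1$ has order $\le 1$ and $g_2$ has order $\le 2$. By Steps 1 and 2,
\begin{equation}\label{H-eq}
(g_1+sg_2)|_\Pi=(s-2)(K_{33}-K_{11})H,
\end{equation}
where $H$ is a polynomial vanishing on $\Pi_0$. By invariance, $g_1$ is a linear combination of $1$, $\tr K$, $\tr{\bigwedge}^2K$ and $\det K$.
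It vanishes when all $K_{ii}=1$, so $g_1=a(\tr K-3)$. Then $H=-a/2$ on the hyperplane $s=0$. This hyperplane meets $\Pi_0$, so $a=0$.

Now \eqref{H-eq} reads $g_2|_\Pi=(s-2)(K_{33}-K_{11})H'$, with $H'=H/s$ a polynomial. Consider the directions $vv^t$, where $v=(1,\pm 1,z)$ and $z^2\neq 1$. They span $\Pi$, and the product
$(s-2)(K_{33}-K_{11})$ has degree $2$ along each of them. Since $g_2$ has order $\le 2$, the polynomial $H'$ is constant, and hence zero.
By symmetry, $g_2$ is divisible by $\prod_{i<j}(K_{ii}-K_{jj})$, which has order $3$. So $g_2=0$.
\end{proof}

\subsection{Extension to the Siegel space}

Formula \eqref{P-modular-eq} defines a homogeneous bundle $\PP$ over $\bH_4$ with the fiber $\C[Q]$. By Pieri's rule, $\De_\ga$ removes one box from the type.
So every set of types closed under removing boxes gives a homogeneous subbundle of $\PP$. The subquotient of type $\alpha$ is $\la^8\ot S_{2\alpha}(E^\vee)$, where $S_{2\alpha}$ is the Schur functor.
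Its invariant sections are Siegel modular forms of weight
$$k(\alpha)=(8-2\alpha_4,\ 8-2\alpha_3,\ 8-2\alpha_2,\ 8-2\alpha_1).$$

\begin{lemma}\label{extension-lem}
The function $P$ is the pull-back of a $G$-invariant holomorphic section of $\PP$ over $\bH_4$.
\end{lemma}

\begin{proof}
We work on $A=G'\backslash\bH_4$ for a neat normal subgroup $G'\sub G$ of finite index, and average at the end.
By \cite{Igusa}, the closure $Z\sub A$ of the Jacobian locus is the divisor of the Schottky form, which is a section of $\la^8$. It is smooth at nonhyperelliptic Jacobians, and the remaining points
have codimension $2$ in $Z$. Hence, $Z$ is normal. Since $-1\in G$, the function $P$ gives a section of a subbundle $\PP'\sub\PP$ of finite rank over the nonhyperelliptic part of $Z$, and so over $Z$.
This section is algebraic, because the Satake boundary of $Z$ has codimension $\ge 2$ (see \cite{Serre}).
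The obstruction to extending it lies in $H^1(A,\PP'\ot\la^{-8})$. So it is enough to check that
$$H^1(A,S_{2\alpha}(E^\vee))=0.$$
By the higher Koecher principle \cite{Lan}, in degrees $<g-1$ the cohomology of an automorphic bundle on $A$ agrees with that of its canonical extension to a toroidal compactification.
The bundle $S_{2\alpha}(E^\vee)$ is the initial term of the dual BGG complex of the representation $V_{2\alpha}$ of $\Sp_8$ with highest weight $2\alpha$, and the corresponding spectral sequence degenerates (see \cite[Ch.\ VI, Thm.\ 5.5]{FC}).
Thus, our group is a subquotient of $H^1(G',V_{2\alpha})$. The latter is zero, as is the first cohomology of any finite dimensional representation of $G'$ (see \cite[Ch.\ IX]{Margulis}).
\end{proof}

We denote the extension again by $P$. By the usual Koecher principle, applied to homogeneous components, we have
$$P=\sum_T P_T\exp(\pi i\tr(T\tau)),$$
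where $T$ runs over positive semidefinite integer symmetric matrices. Set $T_r=\operatorname{diag}(1^r,0^{4-r})$. We claim that
\begin{equation}\label{Fourier-eq}
P_{T_0}=P_{T_1}=P_{T_2}=0, \qquad P_{T_3}=R.
\end{equation}
Indeed, the graph with four loops joined to a central vertex by bridges is adapted to all standard frames, and in its chart $\exp(2\pi i\tau_{ij})=1$ at $t=0$, for $i\ne j$.
So for the standard frame of rank $r$, the polynomial $P_c$ is the sum of $P_T$ over all $T$ with the same diagonal as $T_r$. Such a matrix $T\neq T_r$ is $\GL_4(\Z)$-equivalent to $T_{r'}$ with $r'<r$.
Now \eqref{Fourier-eq} follows by induction from Proposition \ref{vanishing-prop}(ii).

\subsection{End of the proof}

We use Weissauer's vanishing theorem \cite{Weissauer}: a Siegel modular form of weight $k_1\ge\ldots\ge k_g$ for a congruence subgroup is zero if
$$2\cdot\#\{i \ |\ k_i=k_g\}+\#\{i \ |\ k_i=k_g+1\}<2(g-k_g).$$
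For $g=4$ this applies to the weight $(8,8,8,2)$ and to all nonzero even weights with $k_4\le 0$.

\begin{proof}[Proof of Theorem \ref{main-thm} for $g=4$]
If $\alpha$ is maximal with respect to inclusion among the types occurring in $P$, then the corresponding component of $P$ is a modular form of weight $k(\alpha)$.
If $\alpha_1\ge 4$, it must be a constant of weight $0$. It would then occur in $P_{T_0}$, which is zero. Hence, all types in $P$ have $\alpha_1\le 3$.
So $R$ has degree $\le 3$ in $s$, and by Lemma \ref{cube-lem},
$$P_{T_3}=\ka(s-2)^3.$$

Let $\ov{\PP}$ be the quotient of the subbundle of types with $\alpha_1\le 3$ by the subbundle of types with $\alpha_1\le 2$, and let $\ov{P}$ be the image of $P$.
The bundle $\ov{\PP}$ is filtered by degree, and its smallest piece is the subbundle of type $(3)$.
The Casimir element $\mathsf{C}$ of $\mathfrak{sp}_8$ acts on local holomorphic sections of homogeneous bundles, commuting with the group.
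With a suitable normalization, it acts on the bundle of weight $k$ by $\sum_i(k_i-i)^2$. For a type with $\alpha_1=3$ this number is
$$\mathsf{c}_\alpha=(7-2\alpha_4)^2+(6-2\alpha_3)^2+(5-2\alpha_2)^2+4,$$
and $\mathsf{c}_\alpha<\mathsf{c}_{(3)}$ for $\alpha\ne(3)$. The section
$$F=\prod_{\alpha_1=3,\ \alpha\ne(3)}(\mathsf{C}-\mathsf{c}_\alpha)\,\ov{P}$$
lies in the subbundle of type $(3)$, so it is a modular form of weight $(8,8,8,2)$. The operator $\mathsf{C}$ acts on the terms of the Fourier series separately, and the term
$\ka s^3\exp(\pi i\tr(T_3\tau))$ of $\ov{P}$ is already of type $(3)$. Hence, the coefficient of $F$ at $T_3$ is $\ka\prod(\mathsf{c}_{(3)}-\mathsf{c}_\alpha)s^3\ne 0$.
This contradicts Weissauer's theorem.
\end{proof}

\section{Genus $3$}\label{genus3-sec}

\subsection{Elimination of loop momenta}

For $g=3$, the space $\TT$ is a double covering of the complement in $\bH_3$ to the locus of products. It is branched along the hyperelliptic divisor $\chi=0$, where $\chi$ is the product of the $36$ even theta constants.
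Up to a constant, $\phi=\chi^{-1/2}\prod_{i\le j}d\tau_{ij}$ (see \cite{BKMP}). Let $\pa_{ij}$ be the multiple of $\pa/\pa\tau_{ij}$ such that $\pa_{ij}\be(\tau)=Q_{ij}\be(\tau)$.
For a polynomial $P=\sum_I u_IQ^I$ we set
$$P^\flat=\chi^{1/2}\sum_I(-\pa)^I(u_I\chi^{-1/2}).$$
Integrating by parts, we see that $(P-P^\flat)\phi\,\be(\tau)$ is a total derivative away from $\chi=0$. By Lemma \ref{exact-lem}, $P^\flat$ is the only function independent of $p$ with this property.
So the operation $\flat$ kills total derivatives and commutes with modular transformations.
Writing locally $\mu=P_\mu\phi\,\be(\tau)$, we get a modular form $F_\mu=P_\mu^\flat$ of weight $8$ for $G$, defined on $\bH_3\setminus\{\chi=0\}$. This is the push-forward studied in \cite{Witten} and \cite{DFS}.
We have to find a chiral measure with $P^\flat=F_\mu$.

Modulo $G$, the divisor $\chi=0$ has two components. On the first one, $H_0$, the spin structure is the hyperelliptic pencil. The second one, $H_1$, consists of curves $y^2=f'(x)f''(x)$, where the spin structure is
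given by the splitting of the octic into two quartics, and has no sections.

We also need the rank one boundary. After a transformation from $\Sp_6(\Z)$, local coordinates there are $t=\exp(2\pi i\tau_{33}/m)$ and the remaining $\tau_{ij}$, where $m=2$ for an NS node and $m=1$ for a Ramond node.
By a {\it corner} we mean a boundary point corresponding to a general irreducible hyperelliptic curve with one node. Near a corner, $\chi=t^{2m}h$, where $(t,h)$ is a part of a coordinate system, and
one gets a chart of the moduli of stable spin curves by adjoining $\sqrt{h}$.

\begin{definition}
Let $\cA_k$ be the space of meromorphic modular forms $F$ of weight $8$ for $G$, such that $\chi^kF$ is holomorphic, and such that $F\in\OO+th^{-k}\OO$ near each corner.
\end{definition}

Thus, $\cA_0$ is the space of holomorphic modular forms of weight $8$. The proof of the next lemma is modeled on Witten's treatment of genus $2$ in \cite{Witten}.

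\begin{lemma}\label{dim-lem}
For $k=1,2$, one has $\dim\cA_k/\cA_{k-1}\le 1$.
\end{lemma}

\begin{proof}
The leading polar coefficient of $F\in\cA_k$ is a function of degree $k$ on the conormal bundle of the divisor $\chi=0$, with values in $\la^8$. For a local equation $h$, it sends $dh$ to $h^kF$.
It is zero if and only if $F\in\cA_{k-1}$.
For the curve $y^2=f(x)$, set $\eta_j=x^jdx/y$. The conormal line in $\Sym^2E$ is spanned by the conic $\eta_0\eta_2-\eta_1^2$, and $\la$ is trivialized by $\eta_0\wedge\eta_1\wedge\eta_2$.
So on $H_1$ the leading coefficient becomes an $\SL_2$-invariant holomorphic function of $(f',f'')$, homogeneous of degree $12-k$ in each quartic.
When $f=f'f''$ acquires a double root, the $\eta_j$ remain a basis of $E$, and $dh$ has a nonzero limit in $\Sym^2E$. By the condition at the corners, our function tends to zero.
Hence, it is a polynomial divisible by the product of the two discriminants and of the resultant, which has bidegree $(10,10)$.
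The quotient is an invariant of bidegree $(2-k,2-k)$. Such invariants form a line, both for $k=2$ and for $k=1$.
On $H_0$ we get in the same way a polynomial of degree $12-k$ in $f$, divisible by the discriminant. The latter has degree $14$, so this polynomial is zero.
\end{proof}

\begin{lemma}\label{F-mu-lem}
One has $F_\mu\in\cA_2$.
\end{lemma}

\begin{proof}
Recall that $P_\mu$ has degree $\le 2$ in $Q$. Near a point of $H_1$ its coefficients are holomorphic in $\sqrt{h}$. Since $F_\mu$ is even in $\sqrt{h}$, we can replace them with their even parts.
So $F_\mu$ has a pole of order $\le 2$.
At a boundary point where the spin structure has no sections, and in particular at a corner on $H_1$, the section ${\mathbf s}$ generates $\Ber_1$, and $\Om$ is holomorphic apart from the term
$\frac{m}{2\pi i}\log t$ in $\Om_{33}$ (see \cite[Sec.\ 3]{FKP-bd}). By \eqref{Mumford-eq}, $\psi$ has a pole of order $m$ in $t$, while $\phi$ has a pole of order $m+1$.
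Hence, $P_\mu$ is divisible by $t$, and $F_\mu\in th^{-2}\OO$.

Now consider a point of $H_0$. As explained in \cite[Sec.\ 2.2]{FKP-bd}, the periods extend to a morphism from a perfect complex whose Berezinian is $\Ber_1$. Since the spin structure has two sections, this complex has the form
$$(\beta,M):\OO^{3|0}\oplus\OO^{0|2}\to\OO^{0|2},$$
where we can assume that the $A$-periods are given by the projection to $\OO^{3|0}$. Therefore, ${\mathbf s}$ is $\det(M)$ times a generator of $\Ber_1$, and
$$\Om=\Om_0-\beta'M^{-1}\beta,$$
where $\Om_0$ is holomorphic and $\beta$, $\beta'$ have odd holomorphic entries. The entries of $M$ lie in the ideal $\mathcal{J}=(\sqrt{h})+\NN^2$, and $\NN^5=0$.
So the coefficients of $\psi\,\be(\Om)/\be(\tau)$ lie in $\sum_{j\le 2}\mathcal{J}^{10-j}\NN^{2j}\sub(h^4)$. It follows that $F_\mu$ has no pole along $H_0$.
Near a corner on $H_0$, it is thus holomorphic outside the subset $t=h=0$, and so it is holomorphic.
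\end{proof}

\subsection{Two chiral measures}

Let $e_1,\ldots,e_8$ be the standard basis of $\Z^8$, and let $w\in\R^{10}$ be a unit vector. The vectors
$$u_1=e_1+ie_2, \qquad u_2=e_3+ie_4, \qquad u_3=e_5+iw$$
span an isotropic subspace of $\C^8\oplus V$. Consider the theta series
\begin{align*}
\Xi&=\sum_{x_1,x_2\in\Z^8}\det(u_a\cdot x_b)_{a,b\le 2}^4\,\exp\Bigl(\pi i\sum_{a,b\le 2}\tau_{ab}\,x_a\cdot x_b\Bigr),\\
P_w&=\sum_{x_1,x_2,x_3\in\Z^8}\det\bigl(u_a\cdot(x_b+p_b)\bigr)_{a,b\le 3}^4\,\exp\Bigl(\pi i\sum_{a,b\le 3}\tau_{ab}\,x_a\cdot x_b\Bigr).
\end{align*}
The fourth powers of the determinants are pluriharmonic, and summation over $\Z^8$ is invariant under the theta group. So $\Xi$ is a cusp form of weight $8$ for $\Ga_2(1,2)$.
Its Fourier coefficient at the identity matrix is $32$. Similarly, by the analog of \eqref{Weil-eq} in dimension $18$, the product $P_w\be(\tau)$ has weight $9+4=13$, that is, $P_w$ satisfies \eqref{P-modular-eq}.
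The part of $P_w$ with $x_3=0$ is $\Xi\cdot(w\cdot p_3)^4$. Let $P^{(2)}$ be the average of $P_w$ over $w$, normalized so that this part becomes $\Xi\cdot Q_{33}^2$.

By Lemma \ref{field-lem}, there is a holomorphic vector field $v=\sum_{i\le j}v_{ij}\pa_{ij}$ on $\bH_3$, modular of weight $8$ for $G$, which tends to $\Xi\pa_{33}$ as $\tau_{33}\to i\infty$. Set
$$P^{(1)}=\sum_{i\le j}\Bigl(v_{ij}Q_{ij}-\frac{5}{4}\pa_{ij}v_{ij}\Bigr).$$
Then $P^{(1)}\be(\tau)$ is the result of applying to $\be(\tau)$ the linear operator
$$f\mapsto v(f)-\tfrac{5}{4}\operatorname{div}(v)f=-\tfrac{5}{4}f^{9/5}\operatorname{div}(f^{-4/5}v).$$
Since the canonical bundle of $\bH_3$ is $\la^4$, this is an invariant operator $\la^5\to\la^{13}$. Hence, $P^{(1)}$ also satisfies \eqref{P-modular-eq}.

\begin{lemma}\label{two-measures-lem}
For $k=1,2$, one has $(P^{(k)})^\flat\in\cA_k\setminus\cA_{k-1}$.
\end{lemma}

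\begin{proof}
Since $P^{(k)}$ has degree $k$ in $Q$, the pole has order $\le k$. By the Koecher principle, $P^{(k)}$ is holomorphic at the boundary, and its restriction to $t=0$ does not depend on $\tau_{13}$ and $\tau_{23}$.
So this restriction is invariant under $p_j\mapsto p_j+zp_3$, $j=1,2$. Now $P^{(1)}$ is of degree $1$ in $Q$, and $P_w$ depends on $p$ only through the numbers $w\cdot p_j$, and these properties are
preserved by \eqref{Weil-eq}. It follows that on each boundary component $P^{(k)}|_{t=0}$ is a polynomial in $Q_{33}$ alone. Since $\pa_{33}h\in t\OO$, we get $(P^{(k)})^\flat\in\cA_k$.

Let $\Sigma=\sum_T\Sigma_T(Q)\exp(\pi i\tr(T\tau))$ be the component of $P^{(k)}$ of degree $k$ in $Q$. It is a section of $\la^8\ot\Sym^{2k}E^\vee$.
The leading polar coefficient of $(P^{(k)})^\flat$ is a nonzero multiple of the value of $\Sigma$ on the conic $Q$ spanning the conormal line.
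We compute this value for the curves $y^2=x\prod_{i=1}^3((x-z_i^2)^2-q_i)$ with small $q_i$. At $q=0$ we get $\bP^1$ with the points $z_i$ and $-z_i$ identified.
The normalized differentials are proportional to $z_i\,dz/(z^2-z_i^2)$, so for $ij=12,23,31$ we have
$$Q_{ii}=0, \qquad Q_{ij}=\frac{z_i^2-z_j^2}{z_iz_j}, \qquad x_{ij}:=\exp(2\pi i\tau_{ij})=\Bigl(\frac{z_i-z_j}{z_i+z_j}\Bigr)^2.$$
The conic depends holomorphically on $q$. So, up to a nonzero factor, the coefficient of $(q_1q_2q_3)^{1/2}$ in $\Sigma(Q)$ is the sum of $\Sigma_T(Q)\prod x_{ij}^{T_{ij}}$ over all $T$ with diagonal $(1,1,1)$.

Each $\Sigma_T\in\Sym^{2k}\C^3$ is invariant under the stabilizer of $T$ in $\GL_3(\Z)$. Hence, $\Sigma_T=0$ if $T$ has rank $1$. If $T$ is the identity matrix, then on our conic $\Sigma_T$ is zero for $k=1$ and is a multiple of $\sum Q_{ij}^2$ for $k=2$.
The matrices of rank $2$ have one pair of off-diagonal entries $T_{ij}=\pm 1$. They are equivalent to $\operatorname{diag}(1,1,0)$, so for them
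$$\Sigma_T=32\,\bigl((p_i\mp p_j)^2\bigr)^k=32\,(\mp 2Q_{ij})^k.$$
Thus, for $k=1$ the sum is
$$-64\sum Q_{ij}(x_{ij}-x_{ij}^{-1})=512\sum\frac{z_i^2+z_j^2}{z_i^2-z_j^2}.$$
For $k=2$, since $Q_{ij}^2(x_{ij}+x_{ij}^{-1}-2)=16$, the sum is $128\cdot 48+b\sum Q_{ij}^2$ for some constant $b$.
Neither function is identically zero: the first has poles, and the second does not vanish at $z_1=z_2=z_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm} for $g=3$]
By Lemmas \ref{dim-lem}, \ref{F-mu-lem} and \ref{two-measures-lem}, there are constants $b_1$, $b_2$ and a holomorphic modular form $F_0$ of weight $8$, such that
$$F_\mu=\bigl(b_2P^{(2)}+b_1P^{(1)}+F_0\bigr)^\flat.$$
So the chiral measure $(b_2P^{(2)}+b_1P^{(1)}+F_0)\,\phi\,\be(\tau)$ represents the superstring measure.
\end{proof}

Together with Sec.\ \ref{genus4-sec} and Theorem \ref{cusp-thm}, this completes the proof of Theorem \ref{main-thm}.

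\begin{remark}
For the measure $\nu$ just constructed, $\nu-\mu$ is a total derivative near the hyperelliptic points as well. Indeed, we saw that $\mu$ is holomorphic there, and we can choose coordinates so that it is invariant under the involution.
Let $(h,\tau')$ be coordinates on $\bH_3$, and let $\xi=\sqrt{h}$. Modulo total derivatives, $\nu-\mu=\sum_{j\le k}u_j\,\pa_h^j\be(\tau)\,d\xi\,d\tau'$, where the $u_j$ are holomorphic in $(h,\tau')$.
If $k>0$, then the vanishing of $\flat$ forces $u_k$ to be divisible by $h$, and we lower $k$ by subtracting $d\bigl(\frac{\xi u_k}{2h}\pa_h^{k-1}\be(\tau)\,d\tau'\bigr)$. For $k=0$ it forces $u_0=0$.
\end{remark}

\appendix

\section{A regular sequence of quadrics}\label{regular-app}

\begin{lemma}\label{regular-lem}
Let $g\ge 3$. At a general point of $\TT$, the $3g-3$ quadrics $\tr(Q\,\pa_{t_j}\tau)$ form a regular sequence in $\C[V^g]$.
\end{lemma}

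\begin{proof}
These quadrics are the coordinates of $\sum Q_{ij}\om_i\om_j\in H^0(C,\om_C^2)$, where $\om_i$ are the normalized differentials. The condition is Zariski open, so it is enough to check it for one stable curve.
For a curve whose dual graph is trivalent of genus $g$, the quadrics are the $\ell_e^2$.
Take the graph dual to the triangulation of the sphere with vertices $0,1,\ldots,g$, in which $0$ is joined to all other vertices, and $i,j\ge 1$ are joined when $0<|i-j|\le 2$.
Then the momenta of the edges are $p_i$ and $p_i-p_j$. So we have to show that the variety
$$\{p\in V^g \ |\ p_i\cdot p_j=0 \text{ for } |i-j|\le 2\}$$
has dimension $\le 7g+3$. We choose $p_1,p_2,\ldots$ successively. Call an index $i$ special if $p_i\in\C p_{i-1}$, where $p_0=0$. Without special indices the dimension is $9+8+7(g-2)=7g+3$.
A special index $i$ contributes at most $1$ instead of at least $7$. It can raise only the contributions of $i+1$ and $i+2$, each by at most $2$. So the other strata have smaller dimension.
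\end{proof}

\section{A vector field of weight $8$}\label{field-app}

\begin{lemma}\label{field-lem}
Let $\Xi$ be a cusp form of weight $8$ for $\Ga_2(1,2)$. Then there is a $\Ga_3(1,2)$-invariant holomorphic section $v$ of $\la^8\ot T_{\bH_3}$, which tends to $\Xi\pa_{33}$ as $\tau_{33}\to i\infty$.
\end{lemma}

\begin{proof}
The corresponding Klingen Eisenstein series is on the boundary of its range of convergence, so we use an $L^2$ estimate instead.
The section $\Xi\pa_{33}$ and the function $Y=1/((\im\tau)^{-1})_{33}$ are invariant under the stabilizer $G_1\sub G$ of $\pm a_3$. Let $\varphi$ be a smooth function, equal to $0$ for $Y\le Y_0$ and to $1$ for $Y\ge 2Y_0$.
Consider the locally finite sum
$$v_0=\sum_{\ga\in G_1\backslash G}\ga^*\bigl(\varphi(Y)\,\Xi\pa_{33}\bigr).$$
Then $\ov{\pa}v_0$ is a pseudo-Eisenstein series with cuspidal data. So it is rapidly decreasing (see \cite[Sec.\ II.1.10]{MW}), and in particular square integrable. We have
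$$\la^8\ot T_{\bH_3}\simeq\om_{\bH_3}\ot\la^2\ot\Sym^2\bigl({\textstyle\bigwedge}^2E\bigr).$$
The bundle $E$ is Nakano semipositive, hence so are the summands of its tensor powers, and the curvature of $\la$ is a complete K\"ahler form.
By the $L^2$ existence theorem \cite{Demailly}, applied on a finite covering and followed by averaging, there is a square integrable invariant section $v_1$ with $\ov{\pa}v_1=\ov{\pa}v_0$. Set $v=v_0-v_1$.

By the Koecher principle and the invariance under $G_1$, the limit of $v$ as $\tau_{33}\to i\infty$ has the form $\Xi'\pa_{33}$, where $\Xi'$ is a holomorphic function on $\bH_2$.
Let all coordinates except $Y$ range over a small relatively compact open set. If $Y_0$ was chosen large enough, then $v_0=\Xi\pa_{33}$ for $Y>2Y_0$ in this region.
The square of the norm of $(\Xi'-\Xi)\pa_{33}$ is of order $Y^6$ unless $\Xi'=\Xi$, and the volume form is of order $Y^{-4}dY$. Since $v_1$ is square integrable, $\Xi'=\Xi$.
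\end{proof}

\end{document}
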